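\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{thm-restate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=green]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\co}{\colon\thinspace}
\def\Stab {\mathrm{Stab}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Relative cubulations and amalgams over distorted subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct actions of virtually special hyperbolic groups on products of trees, in which prescribed malnormal subgroups are vertex stabilizers and the hyperplanes avoid a prescribed lamination of zero entropy. As an application, we extend the malnormal combination theorem of Hsu and Wise to splittings whose edge groups are distorted and need not be separable.
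\end{abstract}

\maketitle

\section{Introduction}

A basic problem in geometric group theory is to decide which hyperbolic groups act properly and cocompactly on CAT$(0)$ cube complexes. By Agol's theorem \cite{VH} these are the virtually (compact) special groups, and such actions underlie the criteria of Markovic \cite{Markovic} and Ha\"{i}ssinsky \cite{Hais} for a group to be Kleinian. Hsu and Wise \cite{HsuWise} proved that a hyperbolic graph of virtually special groups is cubulated if its edge groups are quasi-convex and almost malnormal. Wise \cite{Wise} removed the assumption of malnormality, and asked what happens without quasi-convexity \cite[Problem 13.15]{WiseICM}.

Positive answers are known for several families of hyperbolic groups: free-by-cyclic groups \cite{HagenWise1,HagenWise2,Linton}, hyperbolic-by-cyclic groups \cite{DKM}, and, most recently, ascending HNN extensions of free groups and one-relator groups \cite{OpenAI}. These results are specific to the families involved. As far as we know, there has been no general combination theorem allowing the edge groups to be both distorted and non-separable.

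The relatively geometric actions of Einstein and Groves \cite{EG} suggest an approach. Suppose that $G = A *_B P$, where $B$ is quasi-convex and almost malnormal in $A$ but distorted in $P$. A relatively geometric action of $(A,\{B\})$ has finite-index subgroups of $B$ as cell stabilizers, and to use it one needs finite quotients of $P$ which detect these subgroups. Such quotients need not exist. For instance, let $P$ be the mapping torus of a non-surjective injective endomorphism $\psi$ of a free group $B$. Then $\psi(B)$ lies in a proper finite-index subgroup of $B$, but $\psi(B)$ and $B$ have the same image in every finite quotient of $P$. One cannot instead ask that hyperplane stabilizers meet the conjugates of $B$ in finite groups, by the examples of Manning and Ruffoni \cite{MR}.

In this paper we construct relative cubulations which lie between these two extremes. Their hyperplane stabilizers may meet $B$ in large subgroups, but they avoid any given {\em thin lamination} (see Definition \ref{def:thin} and Theorem \ref{t:avoid}). We call $B$ {\em thinly distorted} in $P$ if avoiding some thin lamination forces a quasi-convex subgroup of $B$ to be undistorted in $P$. This holds for the vertex groups of any hyperbolic graph of hyperbolic groups whose edge groups are quasi-convex in the vertex groups (Proposition \ref{p:vertex}).

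Combining these actions with the work of Groves and Manning \cite{Omnibus} gives the following.

\begin{theorem} \label{t:amalgam}
Let $A$ and $P$ be virtually special hyperbolic groups, and let $B$ be an infinite common subgroup which is quasi-convex and almost malnormal in $A$. Suppose that either
\begin{enumerate}
\item $A$ is virtually free; or
\item $B$ is thinly distorted in $P$.
\end{enumerate}
Then $A *_B P$ is hyperbolic and virtually special.
\end{theorem}

In the first case nothing at all is assumed about the embedding of $B$ in $P$. The second case leads to a criterion in which distortion is not mentioned. Consider a finite graph of hyperbolic groups, whose edge groups are infinite and quasi-convex in the adjacent vertex groups. For each vertex $v$, choose a finite almost malnormal collection $\mc{B}_v$ of infinite quasi-convex subgroups of $G_v$, so that every incident edge group is conjugate into one of them. Replace $v$ by one vertex for each element of $\mc{B}_v$, and keep the edges. We call the fundamental groups of the components of the resulting graph of groups the {\em cores}.

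\begin{restatable}{theorem}{cores} \label{t:cores}
Let $G$ be a hyperbolic group which is the fundamental group of a finite graph of virtually special hyperbolic groups, with edge groups infinite and quasi-convex in the adjacent vertex groups. Then, for any choice of the collections $\mc{B}_v$, the group $G$ is virtually special if and only if its cores are.
\end{restatable}

The edge groups here need not be quasi-convex or separable in $G$. If they already form almost malnormal collections, then they can be taken as the cores, and the statement is that of Hsu and Wise. Taking mapping tori as cores, we obtain the following.

\begin{corollary} \label{c:partial}
Let $B$ be an infinite, quasi-convex, almost malnormal subgroup of a virtually special hyperbolic group $A$, and let $\psi \co B \to B$ be an injective endomorphism. Suppose that $B$ is free or that $\psi$ is onto. If
\[ G = \langle A, t \mid tbt^{-1} = \psi(b), \ b \in B \rangle \]
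is hyperbolic, then it is virtually special.
\end{corollary}

These results fall short of a full answer to Wise's question. Theorem \ref{t:cores} says nothing when the only choice is $\mc{B}_v = \{G_v\}$, so mapping tori themselves must be taken as input. We also do not know whether Theorem \ref{t:amalgam} holds without either (1) or (2).

Two of our ideas have precedents. Closing up a wall along a peripheral subgroup is a version of the tubing construction for surfaces in $3$--manifolds \cite{FF,CL}. Sparse cuts in peripheral quotients are used in \cite{OpenAI} to deal with the same lack of separability for a specific family of one-relator groups. The preprint \cite{OpenAI} enters our proofs only in the free case of Corollary \ref{c:partial}.

\section{Thin laminations}

A collection $\mc{B}$ of subgroups of $A$ is {\em almost malnormal} if, for $B,B' \in \mc{B}$, the group $aBa^{-1} \cap B'$ is finite unless $B = B'$ and $a \in B$. We use freely that a virtually special hyperbolic group acts properly and cocompactly on a CAT$(0)$ cube complex, and that its quasi-convex subgroups are separable and virtually special (see \cite{HaglundWise,Wise}).

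A {\em line} is a bi-infinite geodesic. We write $\Lambda H$ for the limit set of $H$, and $\partial^2 A$ for the space of pairs of distinct points in the boundary of a hyperbolic group $A$.

\begin{definition} \label{def:thin}
Let $A$ be a hyperbolic group acting properly and cocompactly on a connected, locally finite graph $X$. A {\em lamination} is a closed $A$--invariant subset $\mc{L}$ of $\partial^2 A$, and a {\em leaf} is a line in $X$ whose pair of endpoints lies in $\mc{L}$. Let $p(n)$ be the number of $A$--orbits of ordered pairs of vertices which lie on a common leaf at distance at most $n$. We call $\mc{L}$ {\em thin} if $p(n)$ grows subexponentially. A subgroup $H$ {\em avoids} $\mc{L}$ if no leaf has both endpoints in $\Lambda H$.
\end{definition}

By stability of quasi-geodesics, thinness does not depend on $X$. Finite unions of thin laminations are thin. If $B \le A$ is quasi-convex and $\mc{L}$ is a thin lamination of $B$, then $A \cdot \mc{L}$ is a thin lamination of $A$. Indeed, its leaves stay uniformly close to cosets of $B$, and only finitely many cosets meet a given ball.

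\begin{definition}
A hyperbolic subgroup $B$ of a finitely generated group $P$ is {\em thinly distorted} if there is a thin lamination $\mc{L}$ of $B$ so that every quasi-convex subgroup of $B$ which avoids $\mc{L}$ is undistorted in $P$.
\end{definition}

Our main examples come from the ladders of Mitra \cite{Mitra}.

\begin{proposition} \label{p:vertex}
Suppose that the hyperbolic group $P$ is the fundamental group of a finite graph of hyperbolic groups, with edge groups quasi-convex in the adjacent vertex groups. Then each vertex group $B$ is thinly distorted in $P$.
\end{proposition}
\begin{proof}
Let $T$ be the Bass--Serre tree and let $o$ be a vertex with stabilizer $B$. Let $\mathbb{X}$ be the associated tree of Cayley graphs, with its $1$--Lipschitz projection to $T$ and its vertex spaces $X_v$. It is $\delta$--hyperbolic for some $\delta$.

Given a geodesic segment $\lambda \subset X_o$, Mitra \cite[$\S3$]{Mitra} constructs a subtree $T_\lambda \ni o$ and geodesics $\lambda_v \subset X_v$ for $v \in T_\lambda$, with $\lambda_o = \lambda$. Their union $L$ has the following properties, for a constant $K$ independent of $\lambda$.
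\begin{itemize}
\item[(a)] If $w \ne o$ is a vertex of $T_\lambda$ and $v$ is its neighbor closer to $o$, there is a map $f_w \co \lambda_w \to \lambda_v$ which moves points at most $K$ in $\mathbb{X}$, and sends adjacent vertices to vertices at most $K$ apart in $\lambda_v$.
\item[(b)] There is a retraction $\Pi \co \mathbb{X} \to L$ which sends adjacent vertices to vertices at most $K$ apart in $\mathbb{X}$.
\end{itemize}
Property (a) holds because $\lambda_w$ and a subsegment of $\lambda_v$ both fellow travel one geodesic of the edge space, and (b) is \cite[Theorem 3.8]{Mitra}. Composing the maps $f_w$ gives a retraction $f \co L \to \lambda$.

Call a geodesic in $X_o$ {\em $C$--compressed} if any two of its vertices at distance $\ell \ge 1$ in $X_o$ are at distance at most $C(1+\log \ell)$ in $\mathbb{X}$.

\begin{claim*}
There is a $C$, independent of $\lambda$, so that if $a,a' \in L$ are at most $K$ apart in $\mathbb{X}$, then the segment $[f(a),f(a')] \subset \lambda$ is $C$--compressed.
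\end{claim*}

Apply at most $K$ of the maps $f_w$ to bring $a$ and $a'$ into a common $\lambda_u$. The resulting points are a bounded distance apart in $\mathbb{X}$, and hence in $X_u$. Let $I \subset \lambda_u$ be the segment between them, and let $o = v_0, \ldots, v_n = u$ be the path in $T$.

By (a), the image under $f_w$ of any segment is $K$--dense in the segment between the images of its endpoints. Therefore each vertex $c \in [f(a),f(a')]$ begins a sequence $c = c_0, \ldots , c_n$, with $c_t \in \lambda_{v_t}$, with $c_n \in I$, and with consecutive terms at most $2K$ apart. Projecting to $T$ shows that this sequence is a uniform quasi-geodesic, and that $d(c_t,X_o) \ge t$.

Let $c'$ be a second such vertex, at distance $\ell$ from $c$ in $X_o$. The sequences for $c$ and $c'$ end a bounded distance apart. So some point $m$ on an $\mathbb{X}$--geodesic from $c$ to $c'$ lies within a uniform distance $K'$ of both some $c_t$ and some $c'_{t'}$. Since $c$ and $c'$ are joined by a path of length $\ell$ in $X_o$, we have $d(m,X_o) \le \delta \log_2 \ell + 1$ by \cite[III.H.1.6]{BH}. Hence $t,t' \le \delta\log_2 \ell + 1 + K'$. As $d(c,c') \le 2K(t+t') + 2K'$, the claim follows.

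Let $\mc{L}$ be the set of pairs of endpoints of $C$--compressed lines in $X_o$. It is closed and $B$--invariant. Every leaf is uniformly close to a $C$--compressed line, and balls in $\mathbb{X}$ grow at most exponentially. So $p(n)$ is bounded by a polynomial, and $\mc{L}$ is thin.

Suppose that $H \le B$ is quasi-convex and avoids $\mc{L}$, and fix an $H$--orbit in $X_o$. There is a bound $M$ on the lengths of $C$--compressed subsegments of geodesics with endpoints in this orbit. Otherwise we could translate their midpoints into a compact set by elements of $H$, and pass to a limit to find a leaf with endpoints in $\Lambda H$.

Now let $x,y$ be in the orbit and let $\lambda$ join them in $X_o$. Apply $f \circ \Pi$ to the vertices of an $\mathbb{X}$--geodesic from $x$ to $y$. By (b) and the claim, consecutive images are at most $M$ apart in $\lambda$. Thus $d_{X_o}(x,y) \le M d_{\mathbb{X}}(x,y)$, and $H$ is undistorted in $P$.
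\end{proof}

\section{Sparse systems of hyperplanes} \label{s:sparse}

In this section and the next, $A$ is a hyperbolic group acting properly and cocompactly on a CAT$(0)$ cube complex $X$, and $\mc{B}$ is a finite almost malnormal collection of infinite quasi-convex subgroups. Distances are measured in the $1$--skeleton. Fix a vertex $x_0$, and an integer $\delta \ge 1$ so that triangles are $\delta$--slim and Gromov products satisfy $(x|z)_w \ge \min\{(x|y)_w,(y|z)_w\} - \delta$.

When measuring distances we identify a hyperplane $W$ with the $1$--skeleton of its carrier, which is convex. Recall that if $w$ is the vertex of $W$ closest to $x$, then every vertex of $W$ is joined to $x$ by a geodesic through $w$.

\begin{definition}
A set $\mc{W}$ of hyperplanes is {\em $R$--sparse} if it is invariant under a finite-index subgroup of $A$, and its elements are at distance more than $R$ from each other and from $x_0$.

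A locally finite collection $\mc{Z}$ of connected subgraphs of $X$ is {\em separated} if it is invariant under a finite-index subgroup of $A$, its elements are uniformly quasi-convex, and for each $r$ the sets $N_r(Z) \cap N_r(Z')$, for distinct $Z,Z' \in \mc{Z}$, have uniformly bounded diameter.
\end{definition}

For $B \in \mc{B}$, choose a connected $B$--invariant subgraph $Z_B \ni x_0$ on which $B$ acts cocompactly. By almost malnormality, the $A$--translates of the $Z_B$ form a separated collection $\mc{Z}_0$.

The next lemma says that a sufficiently sparse set of hyperplanes can be absorbed into a separated collection. The hyperplanes are allowed to have unbounded overlap with its elements.

\begin{lemma} \label{l:merge}
Let $\mc{Z}$ be separated and let $\ell \ge 0$. There are constants $\rho$, $R > \rho$ and $\ell' \ge \ell$ so that the following holds for every $R$--sparse $\mc{W}$. Form a graph on $\mc{Z} \sqcup \mc{W}$ by joining $Z$ to $W$ when $d(Z,W) \le \rho$. For each component, take the union of the subgraphs $Z$ and $N_\rho(W)$ corresponding to its vertices.
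\begin{enumerate}
\item These unions form a separated collection $\mc{Z}'$.
\item Suppose that $x_0 \in Z \in \mc{Z}$, and that $Z' \in \mc{Z}'$ comes from the component of $Z$. For every $z' \in Z'$ with $d(x_0,z') \ge \ell'$ there is a $z \in Z$ with $(z|z')_{x_0} \ge \ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constants $K_i$ below depend only on $X$ and $\mc{Z}$, and $R$ is chosen last. Let the elements of $\mc{Z}$ be $\kappa$--quasi-convex, and take an integer $\rho \ge \kappa + 4\delta$. Then for each $r$, if a sufficiently long geodesic lies within $r$ of both $Z \in \mc{Z}$ and a hyperplane $W$, we have $d(Z,W) \le \rho$. We call the vertices of a component the {\em pieces} of the corresponding $Z' \in \mc{Z}'$. The unions are connected, locally finite and invariant under a finite-index subgroup.

We first describe geodesics between points $z,z' \in Z'$. After moving them by at most $\rho$, both points lie in pieces. Take a shortest path between these pieces in the graph. It has the form
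\[ Z_0, W_1, Z_1, \ldots , W_n, Z_n , \]
where $Z_0$ or $Z_n$ is absent if the corresponding end is a hyperplane. If $n = 0$, let $c = \sigma_0$ be a geodesic from $z$ to $z'$. Otherwise, let $\sigma_0$ be a shortest path from $z$ to $W_1$, let $\sigma_n$ be one from $W_n$ to $z'$, and for $0<i<n$ let $\sigma_i$ be one from $W_i$ to $W_{i+1}$. Join these by geodesics $\tau_i \subset W_i$, to obtain
\[ c = \sigma_0 \tau_1 \sigma_1 \cdots \tau_n \sigma_n . \]
Each of $\sigma_{i-1}\tau_i$ and $\tau_i\sigma_i$ is a geodesic, and $|\sigma_i| > R$ for $0<i<n$.

Each nondegenerate $\sigma_i$ lies within some $K_1$ of $Z_i$. Indeed, $\sigma_0$ extends to a geodesic from $z \in Z_0$ to a point of $W_1$ within $\rho$ of $Z_0$, and similarly for $\sigma_n$. For $0<i<n$, the path $\sigma_i$ extends inside $W_i$ and $W_{i+1}$ to an $R$--local geodesic with both endpoints within $\rho$ of $Z_i$, and we apply \cite[III.H.1.13]{BH}.

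Each path $\sigma_{i-1}\tau_i\sigma_i$ is a $(2,K_2)$--quasi-geodesic. If $|\tau_i| \ge 12\delta$, this holds because it is a $12\delta$--local geodesic. If $|\tau_i| < 12\delta$, it holds because $Z_{i-1} \ne Z_i$, so that $\sigma_{i-1}$ and $\sigma_i$ fellow travel for only a bounded time. Every subpath of $c$ of length at most $R$ lies in one of these paths. So for large $R$, the local-to-global principle \cite[Chapitre 3, Th\'eor\`eme 1.4]{CDP} shows that $c$ is a quasi-geodesic with constants independent of $R$.

It follows that each subsegment of a geodesic from $z$ to $z'$ is at Hausdorff distance at most $K_3$ from a subpath of $c$, with initial segments corresponding to initial subpaths. In particular the elements of $\mc{Z}'$ are uniformly quasi-convex.

To prove (2), let $\ell' = \ell + K_1 + K_3$, and construct $c$ starting from the point $x_0$ and the piece $Z_0 = Z$. Either $n=0$ or $|\sigma_0| > R$. So for large $R$, the point at distance $\ell'$ along a geodesic from $x_0$ to $z'$ lies within $K_3$ of $\sigma_0$. It therefore lies within $K_1+K_3$ of some $z \in Z$, and $(z|z')_{x_0} \ge \ell$.

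It remains to bound overlaps. Let $L$ be a large constant independent of $R$, and suppose that $N_r(Z') \cap N_r(Z'')$ has diameter more than $2r + L + 10\delta$. Then some geodesic $\alpha$ of length $L$ is at Hausdorff distance at most $K_4$ from subpaths $c'$ and $c''$ of paths constructed as above in $Z'$ and $Z''$. If $R > L + 2K_4$, at most one element of $\mc{W}$ comes within $K_4$ of $\alpha$. If $Z' \ne Z''$, we may assume that it is not a piece of $Z''$. Then $c''$ lies in a single $\sigma_i$, so $\alpha$ lies within $K_1+K_4$ of a piece $Z \in \mc{Z}$ of $Z''$.

The path $c'$ meets at most one $\tau_i$. It therefore contains a geodesic of length at least $(L - 2K_4)/3$, which lies within $K_1$ of a piece of $Z'$ and within $K_1+2K_4$ of $Z$. For large $L$, this piece is either $Z$ itself or a hyperplane within $\rho$ of $Z$. In both cases $Z' = Z''$, a contradiction.
\end{proof}

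Given a set $\mc{W}$ of hyperplanes, a {\em chamber} is a maximal set of vertices no two of which are separated by an element of $\mc{W}$. Chambers are convex. In the following statement the hyperplanes of different sets $\mc{W}_j$ may cross.

\begin{proposition} \label{p:trees}
Fix $n \ge 1$. Suppose that $\mc{W}_1, \ldots , \mc{W}_n$ are chosen in turn, with $\mc{W}_j$ being $R_j$--sparse for some $R_j$ which is sufficiently large in terms of the previous choices. Let $\mc{W}$ be their union. Then $A$ acts on a finite product of trees $Y$, possibly permuting the factors, so that
\begin{enumerate}
\item Each $B \in \mc{B}$ is the full stabilizer of a vertex $y_B$; and
\item Each hyperplane stabilizer is quasi-convex, and has a finite-index subgroup which preserves an $A$--translate of a chamber of $\mc{W}$.
\end{enumerate}
\end{proposition}
\begin{proof}
By quasi-convexity there is an $\ell_*$ so that, for $B \in \mc{B}$ and any vertex $x$, if $bx_0$ is a closest point of $Bx_0$ to $x$, then $(z|x)_{bx_0} \le \ell_*$ for all $z \in Z_B$. Let $\ell_0 = \ell_* + (n+1)\delta + 1$. At step $j$, apply Lemma \ref{l:merge} to $\mc{Z}_{j-1}$ and $\ell_{j-1}$. This determines $R_j$ and $\ell_j = \ell'$, and then $\mc{Z}_j = \mc{Z}'$ once $\mc{W}_j$ is chosen. Let $\mc{Z} = \mc{Z}_n$, and let $A'$ be a finite-index normal subgroup of $A$ preserving all the $\mc{W}_j$ and $\mc{Z}_j$.

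Each $W \in \mc{W}$ is contained in one element of $\mc{Z}$ and is disjoint from all the others. This is clear at the step where $W$ is introduced. It persists at later steps, because if $W \subset Z$ and $N_\rho(W')$ meets $W$, then $W'$ is joined to $Z$.

Let $T$ be the bipartite graph whose vertices are the chambers and the elements of $\mc{Z}$, with $Q$ joined to $Z$ when $Q \cap Z \neq \emptyset$. It is connected, since an edge of $X$ between two chambers lies in an element of $\mc{Z}$. Suppose that
\[ Q_0, Z_1, Q_1, \ldots , Z_m, Q_m = Q_0 \]
is an embedded cycle, and let $W \in \mc{W}$ separate $Q_0$ from $Q_1$. As $Z_1$ is connected, it meets $W$. The other $Z_i$ are then connected and disjoint from $W$. So $Q_1, \ldots , Q_m$ lie on the same side of $W$, which is absurd. Thus $T$ is a tree.

The chambers and the elements of $\mc{Z}$ are quasi-convex, and form locally finite $A'$--invariant collections. So their $A'$--stabilizers act cocompactly on them and are quasi-convex. An edge stabilizer in $T$ is an intersection $\Stab_{A'}(Q) \cap \Stab_{A'}(Z)$, and so is also quasi-convex.

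For $aA' \in A/A'$, let $T_a$ be the tree built from $a\mc{W}$ and $a\mc{Z}$, and let $Y = \prod T_a$. Then $A$ acts on $Y$, and (2) holds.

Each element of the $A$--invariant collection $\mc{Z}_0$ is absorbed into an element of $a\mc{Z}$, and so determines a vertex of $T_a$. This gives an $A$--equivariant map from $\mc{Z}_0$ to the vertices of $Y$. Let $y_B$ be the image of $Z_B$, which is fixed by $B$. If $Z \in \mc{Z}$ is the element which absorbs $Z_B$, then for $b \in B$ the coordinate of $y_B$ in $T_b$ is $bZ$.

Suppose that some $v \notin B$ fixes $y_B$. Choose $g \in vBv^{-1} \cap A'$ of infinite order. It preserves $bZ$ for every $b \in B$, and by almost malnormality its fixed points at infinity are not in $\Lambda B$. Hence there is a $b \in B$ so that $bx_0$ is a closest point of $Bx_0$ to $g^kx_0$ for infinitely many $k > 0$. The sequences $g^kx_0$ and $g^kbx_0$ have the same limit. So for large such $k$, the point $z_n = b^{-1}g^kbx_0 \in Z$ satisfies $d(x_0,z_n) \ge \ell_n$ and
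\[ (z|z_n)_{x_0} \le \ell_* + \delta \quad \text{for all } z \in Z_B . \]

On the other hand, applying Lemma \ref{l:merge}(2) repeatedly gives points $z_{n-1}, \ldots , z_0$, where $z_j$ lies in the element of $\mc{Z}_j$ absorbing $Z_B$ and $(z_{j-1}|z_j)_{x_0} \ge \ell_{j-1}$. (This inequality implies $d(x_0,z_{j-1}) \ge \ell_{j-1}$, which allows the next application.) Then $z_0 \in Z_B$ and $(z_0|z_n)_{x_0} \ge \ell_0 - n\delta > \ell_* + \delta$. This contradiction proves (1).
\end{proof}

\section{Relative cubulations which avoid a lamination}

We now choose the sparse sets of hyperplanes, using the Lov\'asz Local Lemma \cite[Lemma 5.1.1, Corollary 5.1.2]{AS}. By \cite{VH}, there is a finite-index subgroup $A_0 \le A$ which acts freely on $X$ with special quotient. Let $\mc{O}_1, \ldots , \mc{O}_n$ be the $A_0$--orbits of hyperplanes. No two hyperplanes in the same $\mc{O}_j$ cross, and they can be co-oriented $A_0$--invariantly. Hyperplane stabilizers are quasi-convex, and hence separable.

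\begin{lemma} \label{l:hit}
Let $\mc{L}$ be a thin lamination, let $\mc{O}$ be one of the $\mc{O}_j$, and let $\mc{S}$ be a set of leaves invariant under a finite-index subgroup $A_1 \le A_0$. Suppose there is a $D$ so that every subsegment of length $D$ of a leaf in $\mc{S}$ crosses an element of $\mc{O}$. Then for every $R$ there is an $R$--sparse $\mc{W} \subset \mc{O}$ so that every leaf in $\mc{S}$ crosses an element of $\mc{W}$.
\end{lemma}
\begin{proof}
We may assume that $\mc{S} \neq \emptyset$. Choose $c_0$ so that any two points of $A_1x_0$ are joined by a chain in this orbit with steps at most $c_0$, and take an integer $r \ge 2R + c_0$.

For $W \in \mc{O}$, the elements $a$ with $d(W,aW) \le r + D$ lie in finitely many double cosets of $\Stab(W)$. By separability there is a finite-index normal subgroup $A'$ of $A$, contained in $A_1$, so that distinct elements of $\mc{O}$ in the same $A'$--orbit are more than $r+D$ apart.

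Let $F$ be the free group on the finite set $\mc{O}/A'$. Reading the co-oriented hyperplanes of $\mc{O}$ crossed by a path from $x_0$ defines a map $\theta$ from the vertices of $X$ to $F$. It is well defined because no square is crossed by two elements of $\mc{O}$. It is equivariant for a homomorphism $\theta_* \co A' \to F$, and it is $1$--Lipschitz as a map to the Cayley tree of $F$. All the edges dual to a given $W \in \mc{O}$ have the same image $\theta(W)$.

Consecutive elements of $\mc{O}$ crossed by a leaf in $\mc{S}$ are distinct and at most $D$ apart, so they have different labels. Thus the word read between two vertices $x,y$ of such a leaf is reduced. It equals $\theta(x)^{-1}\theta(y)$, and depends only on the $A'$--orbit of $(x,y)$. Call the words which arise in this way {\em legal}. The number $q(m)$ of legal words of length $m$ is at most $[A:A']\,p(Dm)$, and so grows subexponentially.

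Let $k$ be the largest number of edges within distance $r$ of an edge in the Cayley tree. Choose $m$ so large that
\begin{equation} \label{eq:LLL}
e \left(1-2^{-k}\right)^{\lfloor m/(2r+3) \rfloor} \left( k^2m^2q(m) + 1 \right) \le 1 .
\end{equation}
Let $N$ be a finite-index normal subgroup of $F$ so that the Cayley graph $\Gamma$ of $F/N$ has girth more than $2m$. Mark each edge of $\Gamma$ independently with probability $1/2$. Call an edge {\em isolated} if it is marked and no other edge within distance $r$ is marked. This has probability at least $2^{-k}$.

For each path in $\Gamma$ which reads a legal word of length $m$, consider the event that it contains no isolated edge. The path is a geodesic, so it contains $\lfloor m/(2r+3) \rfloor$ edges which are isolated independently of each other. The event depends on the marks of at most $km$ edges, and each mark is relevant to at most $km\,q(m)$ events. By \eqref{eq:LLL} and the Local Lemma, there is a marking for which every such path contains an isolated edge.

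Let $\mc{W}$ consist of the $W \in \mc{O}$ for which $\theta(W)$ projects to an isolated edge. It is invariant under $\theta_*^{-1}(N)$, and every leaf in $\mc{S}$ crosses one of its elements. If two elements of $\mc{W}$ are at most $r$ apart, then they project to the same edge of $\Gamma$. They then have the same label, so they are equal by the choice of $A'$.

Finally, suppose that every point of $A_1x_0$ is within $R$ of an element of $\mc{W}$. By the choice of $r$, the whole orbit is within $R$ of a single $W$. This is impossible: a leaf in $\mc{S}$ crosses infinitely many disjoint translates of $W$, so $X$ contains points arbitrarily far from $W$. Hence some $A_1$--translate of $\mc{W}$ is $R$--sparse. As $\mc{S}$ is $A_1$--invariant, this translate has the required property.
\end{proof}

A leaf may run parallel to a hyperplane, so a single application of Lemma \ref{l:hit} does not suffice. This is the reason for allowing several steps in Proposition \ref{p:trees}.

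\begin{theorem} \label{t:avoid}
Let $A$ be a virtually special hyperbolic group, let $\mc{B}$ be a finite almost malnormal collection of infinite quasi-convex subgroups, and let $\mc{L}$ be a thin lamination. Then $A$ acts on a finite product of trees so that
\begin{enumerate}
\item Each $B \in \mc{B}$ is the full stabilizer of a vertex; and
\item Each hyperplane stabilizer is quasi-convex and avoids $\mc{L}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We choose sets $\mc{W}_j \subset \mc{O}_j$ in turn, as sparse as Proposition \ref{p:trees} requires, so that the following holds.
\begin{itemize}
\item[$(*_j)$] Every leaf which crosses only hyperplanes of $\mc{O}_1 \cup \cdots \cup \mc{O}_j$ crosses an element of $\mc{W}_1 \cup \cdots \cup \mc{W}_j$.
\end{itemize}
Since every line crosses some hyperplane, $(*_0)$ is vacuous.

Assume $(*_{j-1})$. Let $\mc{S}$ be the set of leaves which cross only hyperplanes of $\mc{O}_1 \cup \cdots \cup \mc{O}_j$, and cross no element of $\mc{W}_1 \cup \cdots \cup \mc{W}_{j-1}$. It is closed under limits, and invariant under a finite-index subgroup $A_1 \le A_0$. Suppose that leaves in $\mc{S}$ have arbitrarily long subsegments crossing no element of $\mc{O}_j$. Translating their midpoints into a compact set by elements of $A_1$ and passing to a limit, we obtain a leaf which violates $(*_{j-1})$. So Lemma \ref{l:hit} applies to $\mc{S}$ and $\mc{O}_j$, and provides $\mc{W}_j$ satisfying $(*_j)$.

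By $(*_n)$, every leaf crosses an element of $\mc{W} = \bigcup \mc{W}_j$. The same limiting argument shows that every sufficiently long subsegment of a leaf does so.

Let $Q$ be a chamber. If $x$ and $y$ are within $r$ of $Q$, then each element of $\mc{W}$ separating them separates one of them from $Q$, so there are at most $2r$ such elements. Therefore no leaf lies in a bounded neighborhood of $Q$. As $Q$ is convex, its stabilizer avoids $\mc{L}$. Since $\mc{L}$ is $A$--invariant, Proposition \ref{p:trees} now gives the required action.
\end{proof}

When $X$ is a tree, no geodesic is parallel to a hyperplane, and we can control arbitrary distortion directly.

\begin{proposition} \label{p:free}
Let $A$ be finitely generated and virtually free, and let $\mc{B}$ be as in Theorem \ref{t:avoid}. Suppose that each $B \in \mc{B}$ is embedded in a hyperbolic group $P_B$. Then $A$ acts on a finite product of trees so that each $B \in \mc{B}$ is the full stabilizer of a vertex, and each hyperplane stabilizer $E$ is quasi-convex, with $E \cap B$ undistorted in $P_B$ for all $B \in \mc{B}$.
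\end{proposition}
\begin{proof}
Take $X$ to be a tree, and let $R = R_1$ be given by Proposition \ref{p:trees} with $n=1$. Define $r$ as in Lemma \ref{l:hit}, using the orbit $Ax_0$, and let $k$ bound the number of edges within $r$ of an edge of $X$. Choose $c>0$ so that
\[ (1-2^{-k})^{\lfloor \ell/(2r+3) \rfloor} \le e^{-2c\ell} \quad \text{for all } \ell \ge 2r+3 . \]

Choose $\kappa$ with $Z_B \subset N_\kappa(Bx_0)$ for all $B$. Call a segment $\sigma = [x,y] \subset gZ_B$ {\em short} if there are $a,a' \in gB$, with $ax_0$ and $a'x_0$ within $\kappa$ of $x$ and $y$, so that $a^{-1}a'$ has length at most $\epsilon|\sigma|$ in $P_B$. There are $C,h$ independent of $\epsilon$ so that the short segments of length $\ell$ fall into at most $Ce^{h\epsilon\ell}$ orbits. Fix $\epsilon>0$ with $h\epsilon < c$.

There is an integer $K$ with the following property, for every $m \ge 1$. If a geodesic in $Z_B$ has no short subsegment with length in $[m,Km]$, then it determines a quasi-geodesic in $P_B$, with constants independent of the geodesic. To see this, take every $m$th vertex, and choose corresponding elements of $B$. Divide the metric of $P_B$ by $m$, which does not increase the hyperbolicity constant. The chosen elements then form a $K$--local quasi-geodesic whose constants do not depend on $m$ or $K$, and the local-to-global principle applies.

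Let $\Gamma$ be the quotient of $X$ by a free normal subgroup of finite index, with girth more than $2Km$. Mark its edges and define isolated edges as in Lemma \ref{l:hit}. For the image of each short segment $\sigma$ with length in $[m,Km]$, consider the event that it contains no isolated edge. This has probability at most $e^{-2c|\sigma|}$. It shares marks with at most $C'|\sigma|\, j e^{h\epsilon j}$ events of length $j$, where $C'$ is independent of $m$ and $\Gamma$.

Give this event the weight $w_\sigma = e^{-c|\sigma|}$. If $m$ is large, the product over the events $\sigma'$ which share marks with $\sigma$ satisfies
\[ \prod_{\sigma'} (1 - w_{\sigma'}) \ge \exp\Big( -2C'|\sigma| \sum_{j \ge m} j e^{(h\epsilon - c)j} \Big) \ge e^{-c|\sigma|} . \]
By the general form of the Local Lemma, there is a marking for which none of the events occurs. Let $\mc{W}$ be the set of lifts of isolated edges. As at the end of the proof of Lemma~\ref{l:hit}, after a translation we may assume that $\mc{W}$ is $R$--sparse.

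Apply Proposition \ref{p:trees}. If $E$ is a hyperplane stabilizer, then a finite-index subgroup of $E \cap B$ preserves both $Z_B$ and a translate $Q$ of a chamber. If these subtrees are disjoint, this subgroup fixes the segment between them and is finite. Otherwise it acts on the subtree $Q \cap Z_B$, which contains no short segment with length in $[m,Km]$. So it is undistorted in $P_B$.
\end{proof}

\section{Criterion for virtual specialness}

The actions constructed above need not be cocompact. We therefore use the following consequence of the results of Groves and Manning.

\begin{lemma} \label{l:improper}
Suppose that a hyperbolic group $G$ acts on a CAT$(0)$ cube complex $Y$ with quasi-convex hyperplane stabilizers. Suppose that each vertex stabilizer is contained in a virtually special hyperbolic subgroup of $G$. Then $G$ is virtually special.
\end{lemma}
\begin{proof}
Fix a vertex $y$. Each hyperplane which separates two points of $Gy$ determines a partition of $G$, and there are finitely many orbits of these partitions. Each partition arises from finitely many hyperplanes. So its stabilizer is quasi-convex, and acts with finitely many orbits on the edges of a Cayley graph which it cuts. Hence $G$ acts cocompactly on the dual cube complex $Y'$, by \cite[Theorem 3.1]{Sageev} (see also \cite[$\S7$]{HruskaWise}).

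A vertex of $Y'$ selects a side of each partition, and so of each hyperplane which separates $Gy$. For every other hyperplane, select the side containing $Gy$. The selected half-spaces intersect pairwise, and all but finitely many contain $y$, so they determine a vertex of $Y$. This assignment is equivariant. Therefore each vertex stabilizer of $Y'$ lies in a virtually special hyperbolic subgroup $H$ of $G$.

As the hyperplane stabilizers of $Y'$ are quasi-convex in $G$, so are all its cell stabilizers \cite[Theorem A]{Omnibus}. A subgroup of $H$ which is undistorted in $G$ is undistorted in $H$, so the cell stabilizers are virtually special. By \cite[Theorem D]{Omnibus}, a hyperbolic group acting cocompactly on a CAT$(0)$ cube complex with quasi-convex, virtually special cell stabilizers is virtually special.
\end{proof}

For the next two statements, let $G$ be the fundamental group of a finite bipartite graph of finitely generated groups, with vertex groups $A_i$ and $P_j$. Suppose that each $A_i$ is hyperbolic, and that the edge groups incident to it form an almost malnormal collection $\mc{B}_i$ of infinite quasi-convex subgroups. For $B \in \mc{B}_i$, write $P_B$ for the vertex group at the other end of the edge, conjugated so that it contains $B$.

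\begin{lemma} \label{l:relhyp}
The group $G$ is hyperbolic relative to $\{P_j\}$. Moreover, let $E$ be a quasi-convex subgroup of $A_i$, and suppose that $a^{-1}Ea \cap B$ is undistorted in $P_B$ for all $a \in A_i$ and $B \in \mc{B}_i$. Then $E$ is undistorted in $G$.
\end{lemma}
\begin{proof}
The pair $(A_i,\mc{B}_i)$ is relatively hyperbolic \cite[Theorem 7.11]{Bowditch}, so its coned-off Cayley graph is fine and hyperbolic. Glue copies of these graphs along their cone points, following the Bass--Serre tree. The copies meet only at cut vertices, so the result is again fine and hyperbolic. The group $G$ acts on it cocompactly, with finite edge stabilizers, and the infinite vertex stabilizers are the conjugates of the $P_j$. This proves the first statement.

The subgroup $E$ is relatively quasi-convex in $A_i$ \cite[Theorem 1.5]{Hruska}. Since the coned-off Cayley graph of $A_i$ is convex in the glued graph, $E$ is relatively quasi-convex in $G$ by the characterization in \cite{MPW}.

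By almost malnormality, a path in the Bass--Serre tree with infinite stabilizer has no vertex of type $A$ in its interior. So every infinite intersection of $E$ with a conjugate of some $P_j$ has the form $E \cap aBa^{-1}$, and is undistorted in that conjugate. A relatively quasi-convex subgroup with this property is undistorted \cite[Theorem 1.4]{Hruska}.
\end{proof}

The case of a single edge in the following result is Theorem \ref{t:amalgam}.

\begin{theorem} \label{t:bipartite}
Suppose that all the $A_i$ and $P_j$ are virtually special hyperbolic groups. Suppose also that, for each $i$, either $A_i$ is virtually free or every $B \in \mc{B}_i$ is thinly distorted in $P_B$. Then $G$ is hyperbolic and virtually special.
\end{theorem}
\begin{proof}
By Lemma \ref{l:relhyp}, $G$ is hyperbolic relative to hyperbolic groups, so it is hyperbolic \cite[Corollary 2.41]{Osin}.

If $A_i$ is virtually free, let $Y_i$ be the product of trees given by Proposition \ref{p:free}. Otherwise, let $\mc{L}_B$ be a thin lamination witnessing the thin distortion of $B \in \mc{B}_i$. Let $Y_i$ be given by Theorem \ref{t:avoid}, applied to the union of the laminations $A_i \cdot \mc{L}_B$.

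Let $E$ be a hyperplane stabilizer of $Y_i$. In the first case it satisfies the hypothesis of Lemma \ref{l:relhyp}, because its conjugates are also hyperplane stabilizers. In the second case, each $a^{-1}Ea \cap B$ is quasi-convex in $B$ and avoids $\mc{L}_B$, so the hypothesis again holds. Thus $E$ is quasi-convex in $G$.

Now replace each vertex of type $A_i$ in the Bass--Serre tree by a copy of $Y_i$. Attach the edge corresponding to the coset $aB$ at the vertex $ay_B$, and then collapse all the edges of the Bass--Serre tree. The result is a tree of CAT$(0)$ cube complexes glued along vertices, and so is a CAT$(0)$ cube complex $Y$ on which $G$ acts. Each hyperplane lies in one copy of some $Y_i$, so hyperplane stabilizers are quasi-convex in $G$.

Since $\Stab_{A_i}(y_B) = B$ and $\mc{B}_i$ is almost malnormal, distinct edges are attached to $Y_i$ at distinct vertices. It follows that each vertex of $Y$ is the image of at most one vertex of type $P$. Its stabilizer is therefore either a conjugate of some $P_j$, or contained in a conjugate of some $A_i$. Lemma \ref{l:improper} completes the proof.
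\end{proof}

We can now prove Theorem \ref{t:cores}, which we state again.

\cores*
\begin{proof}
Replace each vertex $v$ by a star, with $G_v$ at the center and the elements of $\mc{B}_v$ on the edges and outer vertices. Attach each original edge to an outer vertex whose group contains the edge group. This does not change the fundamental group. Collapsing the subgraphs which define the cores exhibits $G$ as a bipartite graph of groups as above, with the $G_v$ as the $A_i$ and the cores as the $P_j$.

By Lemma \ref{l:relhyp} the cores are peripheral subgroups of the hyperbolic group $G$. They are therefore undistorted \cite[Lemma 5.4]{Osin}, and so quasi-convex and hyperbolic. In particular, if $G$ is virtually special then so are the cores.

Conversely, suppose that the cores are virtually special. Each is the fundamental group of a graph of hyperbolic groups, with vertex groups among the elements of the $\mc{B}_v$ and with edge groups quasi-convex in these. By Proposition \ref{p:vertex}, every $B \in \mc{B}_v$ is thinly distorted in its core. So Theorem \ref{t:bipartite} applies, and $G$ is virtually special.
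\end{proof}

\begin{proof}[Proof of Corollary \ref{c:partial}]
In both cases $\psi(B)$ is quasi-convex in $B$, so we may take $\mc{B}_v = \{B\}$. The only core is the mapping torus of $\psi$, which is hyperbolic by the proof above. If $\psi$ is onto, it is virtually special by \cite{DKM} and \cite{VH}. If $B$ is free, it is virtually special by the theorem in \cite[$\S1$]{OpenAI} that every hyperbolic ascending HNN extension of a finitely generated free group is virtually special. Now apply Theorem \ref{t:cores}.
\end{proof}

\end{document}
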